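# Manin's conjecture for one-sided equivariant compactifications of PGL₂

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective compactification of a form $G$ of $\mathrm{PGL}_2$ over a number field, equivariant for left multiplication only. We prove the Manin–Peyre conjecture for $X$ whenever $X$ is of Fano type or $G$ is not split. For the remaining $X$ we prove the conjectured order of magnitude, and we deduce the asymptotic formula from the $abc$ conjecture.

## 1. Introduction

Let $F$ be a number field with adele ring $\mathbb A$. Let $Q$ be a quaternion algebra over $F$, possibly $M_2(F)$, and put $G=Q^\times/\mathbb G_m$. Let $X$ be a smooth projective variety containing $G$ as a dense open subset, such that left multiplication extends to an action on $X$. Fix any adelic metric on $K_X$, with anticanonical height $H$. Put
$$N(B)=\#\{\gamma\in G(F):H(\gamma)\le B\},\qquad \rho=\operatorname{rank}\operatorname{Pic}X .$$
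Since $X$ is $F$-rational, the conjecture of Manin and Peyre [FMT, P1] predicts
$$N(B)\sim\alpha(X)\,\tau(X(\mathbb A))\,B(\log B)^{\rho-1},\tag{1.1}$$
where $\alpha(X)$ is the effective cone constant and $\tau$ is the Tamagawa measure.

**Theorem 1.**

(a) For every such $X$, we have $N(B)\asymp B(\log B)^{\rho-1}$ as $B\to\infty$.

(b) Formula (1.1) holds, and the points counted equidistribute in $X(\mathbb A)$ with respect to $\tau$, in each of the following cases:

1. $X_{\bar F}$ is of Fano type, for example Fano or weak Fano. More generally, it suffices that the invariant $\sigma(X)$ of (2.6) is less than $2$.
2. $Q$ is a division algebra, and $X$ is arbitrary.
3. The $abc$ conjecture holds over $F$, and $X$ is arbitrary.

For split $G$ and $\sigma(X)\ge2$, the asymptotic formula thus remains conditional. Everything else is unconditional. Part (a) has no analogue for general rational threefolds with big anticanonical class, even after removing a thin set [LT].

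**Corollary 2.** Let $Y_n$ be the blow-up of $\mathbb P^3_F$ along $n$ distinct $F$-lines in one ruling of a smooth quadric. Then (1.1) holds on the complement of the preimage of the quadric, with
$$\rho=n+1,\qquad \alpha(Y_n)=\frac1{4\,n!}\Big(1-\frac{n}{3\cdot2^{n-2}}\Big).$$
In particular, the number of quadruples of distinct points of $\mathbb P^1(F)$ with a given cross-ratio in $F\setminus\{0,1\}$ and product of heights at most $B$ is asymptotic to $cB(\log B)^4$, with $c>0$.

### Previous results

Manin's conjecture is known for flag varieties [FMT], toric varieties [BT], and compactifications of vector groups [CT1]. It is also known for wonderful compactifications of semisimple groups [STT, GMO] and for bi-equivariant compactifications of unipotent groups [ST]. The proofs for non-commutative groups use both the left and the right action.

For one-sided compactifications much less is known. For the solvable $ax+b$ group over $\mathbb Q$, Wang [Wa] treated all sufficiently split compactifications, completing work of Tanimoto and Tschinkel [TT]. For $\mathrm{PGL}_2$, Takloo-Bighash and Tanimoto [TBT] treated the single variety $Y_1$, which is also toric, with a power-saving error term. They identified a basic obstacle: the boundary need not generate the effective cone, and then the volume of a height ball gives the wrong constant.

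For $n\ge3$ the connected automorphism group of $Y_n$ is $\mathrm{PGL}_2$. So none of these results applies to $Y_n$, nor does the work on spherical Fano threefolds [BBDG]. To my knowledge, (1.1) is new even for $Y_3$, the Fano threefold of Mori–Mukai type 4.6.

### Method

The starting point is an idea of Hassett and Tschinkel [HT]. They resolve the orbit closure of a binary form by recording how its roots collide. They then read off the exponent in the integral point count of [DRS] from the effective cone. Their resolutions are the varieties $Y_n$.

In §2 we describe an arbitrary $X$ by such collision data. The same data describe local heights on the Bruhat–Tits trees (§3). We then count points with the heights for all divisors prescribed at once, as proposed by Peyre [P2]. Outside the dual of the effective cone there are no rational points. Inside it, the inequalities defining the cone, together with a Diophantine inequality on $\mathbb P^1$, keep a typical adelic point from going far into the cusp (§4). One Hecke operator then gives equidistribution (§5).

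## 2. Geometry

Write $\bar X=X_{\bar F}$. Let $D_i$, $i\in I$, be the geometric components of $X\setminus G$, and let $\mathcal A$ be the set of Galois orbits in $I$. For $\alpha\in\mathcal A$ put $D_\alpha=\sum_{i\in\alpha}D_i$, and let $F_\alpha$ be the field of definition of one of these $D_i$.

The group $G$ is the complement of the quadric $\mathrm{Nrd}=0$ in $\mathbb P(Q)=\mathbb P^3$. Hence the $D_\alpha$ form a basis of a subgroup of index $2$ in $\operatorname{Pic}X$. We view $L=\sum l_\alpha D_\alpha$ as the linear form $L(u)=\sum l_\alpha u_\alpha$ on $\mathbb R^{\mathcal A}$. Let $\mathcal C\subset\mathbb R_{\ge0}^{\mathcal A}$ be the dual of the effective cone.

Let $\omega$ be a nonzero invariant $3$-form on $G$, and write $-\operatorname{div}\omega=\sum\kappa_iD_i$. Because of the index $2$,
$$\alpha(X)=\frac1{2(\rho-1)!}\int_{\mathcal C}e^{-\kappa\cdot u}\,du.\tag{2.1}$$

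### Types

Fix an isomorphism $Q\otimes\bar F\cong M_2(\bar F)$, defined over $F$ if $Q$ is split. Represent points of $\mathbb P^1(\bar F)$ by vectors. Let $k\supset\bar F$ be a field with a discrete valuation $\nu$ that is trivial on $\bar F$. The valuation of a vector or matrix is the minimum over its entries.

Represent $g\in G(k)$ by a matrix of valuation $0$, and put
$$d(g)=\nu(\det g),\qquad b_x(g)=\nu(gx)\quad(x\in\mathbb P^1(\bar F)).$$
Then $0\le b_x\le d$. At most one $x$ has $b_x>0$, because two distinct points give a basis. The **type** of $g$ is $(x,a,b)$, where $b=b_x$ is the largest of these numbers and $a=d-b$. If $b=0$, the point $x$ is disregarded.

Types are coordinates on the Luna–Vust space of invariant valuations [LV]. In [HT], the divisor where all roots collide has $(a,b)=(1,0)$. The divisor where all roots but $x$ collide has type $(x,0,1)$.

For $0\neq f\in\operatorname{Sym}^{2m}\bar F^2$, let $W_f\subset\bar F[G]$ be the span of the coordinates of $g\mapsto(\det g)^{-m}\operatorname{Sym}^{2m}(g)f$. These are exactly the irreducible submodules of $\bar F[G]$ under left translation. Factor $f$ into vectors. By Gauss's lemma, for $g$ of type $(x,a,b)$,
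$$\max_{\phi\in W_f}\big(-\nu(\phi(g))\big)=m(a+b)-b\operatorname{mult}_xf .$$

Let $(x_i,a_i,b_i)$ be the type of the generic point of $G$ with respect to $\operatorname{ord}_{D_i}$. Put $d_i=a_i+b_i$. This number is constant on Galois orbits, since it can be defined using $\mathrm{Nrd}$. For $L=\sum l_iD_i$, the $G$-module $H^0(\bar X,L)\subset \bar F[G]$ is the sum of the $W_f$ it contains, and
$$W_f\subset H^0(\bar X,L)\iff md_i-b_i\operatorname{mult}_{x_i}f\le l_i\ \text{ for all }i.\tag{2.2}$$

Let $\nu(L,g)$ be the valuation at $g$ of a local equation of $L$ near the specialization of $g$. If $L$ is base point free, then
$$\nu(L,g)=\max_{W_f\subset H^0(\bar X,L)}\big(m(a+b)-b\operatorname{mult}_xf\big).\tag{2.3}$$
Any finite collection of the $W_f$ spanning $H^0(\bar X,L)$ suffices in this maximum.

Write each $D_j$ as a difference of very ample divisors supported on the boundary. Then (2.3) gives
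$$\nu(D_j,g)=\psi_j(x,a,b),\qquad\psi_j(x_i,a_i,b_i)=\delta_{ij}.\tag{2.4}$$
Here $\psi_j$ is integer-valued and positively homogeneous of degree one in $(a,b)$. Therefore the $D_i$ have distinct types, and $\gcd(a_i,b_i)=1$. In particular $d_i\ge1$, and $b_i\ge2$ implies $a_i\ge1$.

### The effective cone

For $x\in\mathbb P^1(\bar F)$ put
$$\Lambda_x=\sum_id_iD_i-2\sum_{i:\,x_i=x}b_iD_i .$$

**Lemma 2.1.** The classes $\Lambda_x$ are effective and nonzero. Together with the $D_i$, they generate the effective cone of $\bar X$.

*Proof.* By (2.2), $H^0(\bar X,\Lambda_x)$ contains the three-dimensional space $W_{x^2}$. The condition in (2.2) says that $L\ge\frac12\sum_x(\operatorname{mult}_xf)\Lambda_x$. ∎

Let $\nu_0$ be the order of vanishing along the quadric in $\mathbb P(Q)$. It has $(a,b)=(1,0)$. The integers $n_i=\nu_0(D_i)\ge0$ are constant on Galois orbits. If $W_f\subset H^0(\bar X,L)$, then $\nu_0(L)\ge m\ge0$. Hence
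$$\mathbf n:=(\nu_0(D_\alpha))_\alpha\in\mathcal C .$$

**Lemma 2.2.**

(a) For some $\alpha$, the integer $[F_\alpha:F]\,d_\alpha$ is odd. Also $\mathbf n\ne0$.

(b) At most two indices $i$ have both $n_i>0$ and $b_i\ge2$.

(c) Some $i$ has $b_i\le1$ or $a_i\ge2$.

(d) If all $a_i$ vanish, then $\bar X\cong(\mathbb P^1)^3$.

*Proof.* The divisor of $\det g/g_{11}^2$ on $\bar X$ is congruent to $\sum d_iD_i$ modulo $2$. Applying $\nu_0$ shows that $\sum d_in_i$ is odd. This gives (a).

If some $b_i=0$, then $D_i$ has the type of $\nu_0$, so $n_j=\delta_{ij}$. Then (b) and (c) hold and (d) is vacuous. So assume that all $b_i\ge1$.

For an ample $\mathbb Q$-divisor $L=\sum l_iD_i$, put $M=\sum n_il_i$. Apply (2.2) and (2.3) to multiples of $L$. This shows that $M$ is the largest rational $m\geq 0$ satisfying
$$\sum_x\max\Big(0,\ \max_{x_i=x}\frac{md_i-l_i}{b_i}\Big)\le2m .$$
By continuity, equality holds at $m=M$. Thus $\sum_{i\in J}(Md_i-l_i)/b_i=2M$ for some $J\subset I$. Finitely many proper subspaces cannot cover the rational ample cone, so for some $J$ this identity holds for all $L$. By (a), $J\neq\emptyset$.

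Put $\Delta=|J|-2+\sum_{i\in J}a_i/b_i$. Comparing coefficients of $l_i$ gives $n_i\Delta=1/b_i$ for $i\in J$, and $n_i=0$ otherwise. Since the $n_i$ are nonnegative integers,
$$0<\Delta\le1/b_i\qquad(i\in J).\tag{2.5}$$

If $|J|\ge3$, then $\Delta\ge1$, so $b_i=1$ on $J$. This proves (b).

If (c) fails, then all $a_i=1$ and all $b_i\ge2$. Then $|J|=1$ gives $\Delta<0$, and $|J|\ge2$ gives $\Delta>1/b_i$. Both contradict (2.5).

In (d), the types are $(x_i,0,1)$ with distinct $x_i$. Formula (2.3) for $\operatorname{ord}_{D_i}$ gives $l_i\le M$. So we may take $J=I$, and (2.5) gives $|I|=3$. The compactification $g\mapsto(gx_1,gx_2,gx_3)\in(\mathbb P^1)^3$ has the same three boundary types. By (2.2), the section ring of $L$ is the section ring of a big divisor on $(\mathbb P^1)^3$. Such a divisor is ample, and taking Proj proves (d). ∎

Define
$$\sigma_x=\max\Big(\{0\}\cup\{1-a_i/b_i:\ x_i=x,\ b_i\ge2\}\Big),\qquad\sigma(X)=\sum_x\sigma_x.\tag{2.6}$$

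**Lemma 2.3.** If $\bar X$ is of Fano type, then $\sigma(X)<2$.

*Proof.* There are $k\ge1$ and $\phi\in H^0(\bar X,k\sum\kappa_iD_i)$ such that the pair $(\bar X,\frac1k\operatorname{div}(\phi\,\omega^{-k}))$ is klt. The form $\omega$ has a double pole along the quadric in $\mathbb P^3$. Hence $\nu_0(\phi)/k+2<1$. So this space of sections contains some $W_f$ with $m>k$.

We use the identity $\kappa_i=a_i+1$, proved independently in (3.1). By (2.2),
$$b_i\operatorname{mult}_{x_i}f\ge m(a_i+b_i)-k(a_i+1)>m(b_i-1).$$
For $b_i\ge2$ this gives $\operatorname{mult}_{x_i}f/m>1-1/b_i\ge1-a_i/b_i$. Since $\sum_x\operatorname{mult}_xf=2m$, the lemma follows. ∎

## 3. Volumes

Normalize absolute values so that the product formula holds. Let $q=q_v$ be the size of the residue field at $v$. On $G(F_v)$ put $H_v=\|\omega\|_v$ and $\tau_v=H_v^{-1}|\omega|_v$. Then $H=\prod H_v$, and $\tau_v$ extends to a finite measure on $X(F_v)$ for which the boundary is null.

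Choose a finite set $\Sigma\subset\mathbb P^1(\bar F)$ containing the $x_i$ and the factors of the finitely many forms $f$ used in (2.4). If $Q$ is split, take $\Sigma$ Galois-stable. Choose a finite Galois extension $E/F$ over which all these data are defined.

Let $S$ be any sufficiently large finite set of places. It contains the archimedean places and those ramified in $E$. Outside $S$, the smooth variety $X$, the action, the form $\omega$, the metric and the chosen generating sections spread out, and the points of $\Sigma$ have distinct reductions. Extend each $v\notin S$ to $E$. Then every $g\in G(F_v)$ has a type with $x\in\Sigma$, and (2.4) holds for $v$ with the same proof.

For $v\notin S$ let $K_v=G(\mathcal O_v)$. The set $\mathcal T_v=K_v\backslash G(F_v)$ is the vertex set of the $(q+1)$-regular tree, with origin $o=K_v$. For $g\in\mathcal T_v$ put
$$\mathbf h_v(g)=\big(v(D_\alpha,g)\log q\big)_\alpha,\qquad\mu_v(g)=H_v(g)^{-1}=e^{-\kappa\cdot\mathbf h_v(g)}.$$
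The image of $\tau_v$ on $\mathcal T_v$ is $(1-q^{-2})\mu_v$.

Let $M_{i,v}$ be the set of vertices of type $(x_i,a_i,b_i)$. If $i\in\alpha$, then $\mathbf h_v=e_\alpha\log q$ on $M_{i,v}$, where $e_\alpha$ is the standard basis vector. Call a vertex **regular** if it is $o$ or lies in some $M_{i,v}$.

**Lemma 3.1.** If $D_i$ is defined over $F_v$, then $\mu_v(M_{i,v})=q^{-1}+O(q^{-3/2})$. Otherwise $M_{i,v}$ is empty. The irregular vertices have mass $O(q^{-2})$.

*Proof.* By (2.4), a point of $M_{i,v}$ reduces to $D_i$ and to no other component. This forces $D_i$ to be Frobenius-stable.

Near the generic point of $D_i$, let $t$ be a local equation of $D_i$, and represent $g$ by a nowhere vanishing matrix of regular functions. Then $\det g$ is $t^{d_i}$ times a unit. For $x\in\Sigma$, the vector $gx$ is $t^{b_x}$ times a nowhere vanishing vector. Spreading out, we find a dense open $D_i^\circ\subset D_i$ such that every $\mathcal O_v$-point meeting $D_i^\circ$ transversally lies in $M_{i,v}$.

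Each residue disc has $\tau_v$-mass $q^{-3}$. In a disc over $D_i^\circ$, the nontransversal points have proportion $1/q$. Only $O(q)$ boundary points modulo $v$ lie outside the sets $D_i^\circ$. The Lang–Weil estimate finishes the proof. ∎

Suppose that $Q$ is split or that $v$ splits completely in $E$. Identify $K_vg$ with the lattice class of $g^{-1}\mathcal O_v^2$. Then $d(g)$ is the distance from $o$ to $g$. For $x\in\mathbb P^1(F_v)$, the number $b_x(g)$ is the length of the overlap of $[o,g]$ with the ray $[o,x)$.

If $D_i$ is defined over $F_v$, let $z_{i,v}$ be the vertex at distance $b_i$ along $[o,x_i)$. Then:

> (∗) $M_{i,v}$ is contained in the sphere of radius $a_i$ about $z_{i,v}$, and omits a proportion $O(1/q)$ of it.

Indeed, only the branches towards $o$ and towards points of $\Sigma$ are omitted. Thus $\mu_v(M_{i,v})\sim q^{a_i-\kappa_i}$ for large completely split $v$. Comparing with Lemma 3.1,
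$$\kappa_i=a_i+1.\tag{3.1}$$
So $a_i$ and $b_i$ depend only on the Galois orbit of $i$.

Put $K^S=\prod_{v\notin S}K_v$ and $\mathcal V=K^S\backslash G(\mathbb A^S)$. We regard elements of $\mathcal V$ as adelic cosets with component $1$ at $S$. On $\mathcal V$ put $\mathbf h=\sum\mathbf h_v$ and $\mu=\prod\mu_v$. Fix a nonnegative $w\in C_c(\mathbb R^{\mathcal A})$, and define
$$\mu_t(g)=w(\mathbf h(g)-t)\,\mu(g)\qquad(t\in\mathbb R^{\mathcal A}).$$

The Artin $L$-function of $\operatorname{Pic}\bar X$ is $L(s)=\prod_\alpha\zeta_{F_\alpha}(s)$. Put
$$c_S=\lim_{s\to1}(s-1)^\rho L^S(s)\cdot\prod_{v\notin S}L_v(1)^{-1}\mu_v(\mathcal T_v).$$
By the definition of $\tau$, its image on $X(F_S)$ is
$$|\operatorname{disc}F|^{-3/2}\prod_{v\notin S}(1-q_v^{-2})\cdot c_S\,\tau_S,\qquad\text{where }\tau_S=\prod_{v\in S}\tau_v.\tag{3.2}$$

The next lemma is a variant of the volume estimates in [CT2].

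**Lemma 3.2.** We have $\mu_t(\mathcal V)\ll_w1$ uniformly in $t$. Let $\chi$ be a Hecke character with $\chi^2=1$, unramified outside $S$. As $\min_\alpha t_\alpha\to\infty$,
$$\int\chi(\operatorname{Nrd}g)\,d\mu_t\longrightarrow\begin{cases}c_S\int w&\text{if }\chi=1,\\0&\text{otherwise.}\end{cases}$$

*Proof.* Let $\chi_\alpha=(\chi\circ N_{F_\alpha/F})^{d_\alpha}$. Consider the measure on $\mathbb R$
$$\lambda_\alpha=\sum_{\mathfrak a}\chi_\alpha(\mathfrak a)(N\mathfrak a)^{-1}\delta_{\log N\mathfrak a},$$
where $\mathfrak a$ runs over the integral ideals of $F_\alpha$ prime to $S$. By the count of ideals in ray classes, $|\lambda_\alpha|$ is uniformly bounded on unit intervals. For the same reason, its translates towards infinity converge vaguely to Lebesgue measure times $\operatorname{Res}_{s=1}L^S(s,\chi_\alpha)$.

The measure $\bigotimes\lambda_\alpha$ is a convolution of Euler factors. By Lemma 3.1, its factor at $v$ and the measure $(\mathbf h_v)_*(\chi_v(\mathrm{Nrd})\mu_v)$ both equal
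$$\delta_0+q^{-1}\sum_\alpha r_\alpha(v)\chi(v)^{d_\alpha}\delta_{e_\alpha\log q}+O(q^{-3/2})$$
in total variation. Here $r_\alpha(v)$ is the number of degree one primes of $F_\alpha$ over $v$.

Dividing by the Euler factors gives
$$\mathbf h_*(\chi(\mathrm{Nrd})\mu)=\vartheta*\bigotimes\lambda_\alpha ,$$
where $\vartheta$ has finite total variation. Dominated convergence gives the bound and the limit. If $\chi\ne1$, then some $\chi_\alpha\ne1$ by Lemma 2.2(a), so the limit is zero. ∎

Prescribing the components of $g$ at finitely many places only shifts the window. Thus, for any finite collection $r$ of components,
$$\mu_t\{g\text{ has the components }r\}\ll\mu(r).\tag{3.3}$$

## 4. Control of the cusp

In this section $G=\mathrm{PGL}_2$. Use the maximum norm on $F_v^2$ at finite places, the Euclidean norm at real places, and its square at complex places. For $\xi\in\mathbb P^1(F)$ and $g\in G(\mathbb A)$ put
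$$h(\xi)=\sum_v\log\|\xi\|_v,\qquad\ell(g,\xi)=\prod_v\frac{\|g_v\xi\|_v^2}{|\det g_v|_v},\qquad\operatorname{ht}(g)=\max\Big(1,\max_\xi\ell(g,\xi)^{-1}\Big).$$
The function $\operatorname{ht}$ measures height in the cusp of $G(\mathbb A)/G(F)$.

**Lemma 4.1.** If $\xi_0$ minimizes $\ell(y,\cdot)$, then
$$\#\{\xi\ne\xi_0:\ell(y,\xi)\le Y\}\ll_FY,$$
uniformly in $y\in G(\mathbb A)$ and $Y>0$.

*Proof.* Using $G(F)$ and the Iwasawa decomposition, we may assume that $\xi_0=(1,0)$ and $y=\left(\begin{smallmatrix}c&cn\\0&1\end{smallmatrix}\right)$. Minkowski's theorem gives $|c|=\ell(y,\xi_0)\ll1$.

If $\xi=(r,1)$ is counted, then
$$\prod_v\max(1,|c_v(r+n_v)|_v)\le R:=(|c|Y)^{1/2}.$$
In particular $R\ge1$. Round the archimedean factors up to powers of $2$. There are $O(R)$ possibilities for the resulting tuple of factors. Each tuple confines $r$ to a translate of an adelic box of volume $O(R/|c|)$. Such a box contains $O(1+R/|c|)=O(R/|c|)$ elements of $F$. The total is $O(R^2/|c|)=O(Y)$. ∎

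### A Diophantine inequality

For $v\notin S$ and $x\in\Sigma\cap\mathbb P^1(F_v)$, let $k_v(\xi,x)=v(\det(\xi,x))$, computed with primitive vectors.

A **skeleton** $s$ is a finite set of places outside $S$, each labelled by an index $i=i_v$ such that $b_i\ge2$ and $D_i$ is defined over $F_v$. Given $\xi$ and $v\in s$, write $k_v=\min(b_{i_v},k_v(\xi,x_{i_v}))$.

Consider real numbers $c_i$, defined for $b_i\ge2$ and constant on Galois orbits. Call them **admissible** if
$$\sum_{v\in s}(2k_v-b_{i_v})\log q_v\le(2+\varepsilon)h(\xi)+\sum_{v\in s}c_{i_v}\log q_v+O_\varepsilon(1)\tag{4.1}$$
for all $\varepsilon>0$, all skeletons $s$, and all $\xi\in\mathbb P^1(F)\setminus\Sigma$.

Call $u\in\operatorname{int}\mathcal C$ **good** if, for some admissible family,
$$\Theta(u):=\sum_{b_\alpha\le1}d_\alpha u_\alpha+\sum_{b_\alpha\ge2}(a_\alpha-c_\alpha)u_\alpha>0 .$$

**Lemma 4.2.** The good vectors form a nonempty open cone. If $\sigma(X)<2$, or if $abc$ holds over $F$, then every $u\in\operatorname{int}\mathcal C$ is good.

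*Proof.* Let $O\subset\Sigma$ be a Galois orbit. Apply the product formula to the value at $\xi$ of the binary form defining $O$. This gives Liouville's inequality
$$\sum_{v\notin S}\ \sum_{x\in O\cap\mathbb P^1(F_v)}k_v(\xi,x)\log q_v\le|O|\,h(\xi)+O(1).\tag{4.2}$$

Take Galois-invariant weights $\lambda_x\ge0$ on $\Sigma$ with $\sum\lambda_x\le2$. For $0\le k\le b$ we have $2k-b\le\lambda_x k+(1-\lambda_x)b$. So (4.2) shows that $c_i=(1-\lambda_{x_i})b_i$ is admissible.

If $\sigma(X)<2$, choose $\lambda_x>\sigma_x$ for all $x\in\Sigma$. Then all coefficients of $\Theta$ are positive.

For general $X$, put $\lambda_{x_i}=1$ for the indices in Lemma 2.2(b), and $\lambda_x=0$ elsewhere. Then $\Theta(\mathbf n)>0$. So interior points of $\mathcal C$ near $\mathbf n$ are good.

Finally, by Belyi's theorem, the $abc$ conjecture implies
$$\sum_{v\in R(\xi)}\log q_v\ge(|\Sigma|-2-\varepsilon)h(\xi)-O_\varepsilon(1);$$
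see [El, vF]. Here $R(\xi)$ is the set of $v\notin S$ at which $\xi$ is congruent to a point of $\Sigma$. Subtract this from (4.2) summed over all orbits. We obtain
$$\sum_{v\in s}\max(k_v-1,0)\log q_v\le(2+\varepsilon)h(\xi)+O_\varepsilon(1).$$
Since $2k-b\le k$, the family $c_i=1$ is admissible. The coefficients of $\Theta$ are then nonnegative, and one is positive by Lemma 2.2(c). ∎

This is the only place where $abc$ is used.

### The main estimate

**Proposition 4.3.** Let $u$ be good. There is $\delta>0$ such that, for every $\eta>0$,
$$\mu_t\{g:\ g_{v_0}=o,\ \operatorname{ht}(zg)>e^{\eta T}\}\longrightarrow0\qquad(T\to\infty).$$
The convergence is uniform over $|t-Tu|\le\delta T$, places $v_0\notin S$, and vertices $z\in\mathcal T_{v_0}$ with $d(z)\log q_{v_0}\le\delta T$. Here $zg$ denotes $g$ with its component at $v_0$ replaced by $z$.

*Proof.* We take $\delta\le1$. The constants in $O(T)$ and $O(\delta T)$ below do not depend on $\delta$ or $\eta$.

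**Step 0: reduction and notation.** By Lemma 3.1, the sum of $\mu(r)$ over all finite collections $r$ of irregular components converges. By (3.3), we may therefore fix the irregular components of $g$. Deleting them changes $\mathbf h$ and $\log\operatorname{ht}$ by a bounded amount. So it suffices to prove $\mu(\mathcal B)\to0$ for every $\eta>0$, where
$$\mathcal B=\{g\text{ everywhere regular}:\ g_{v_0}=o,\ |\mathbf h(g)-Tu|\le2\delta T,\ \operatorname{ht}(zg)>e^{\eta T}\}.$$

For $g\in\mathcal B$ we have $\sum d(g_v)\log q_v=O(T)$. Thus $g_v=o$ unless $q_v\le e^{CT}$, for a fixed constant $C$. Call $\xi$ a *witness* for $g$ if $\ell(zg,\xi)<e^{-\eta T}$. Every $g\in\mathcal B$ has a witness, and every witness has $h(\xi)=O(T)$.

The components of $g$ with $b\ge2$ define a skeleton $s$. We consider only skeletons arising from $\mathcal B$. Define $y=y(s)\in\mathcal V$ by
$$y_v=z_{i_v,v}\ \ (v\in s),\qquad y_{v_0}=z,\qquad y_v=o\ \text{ otherwise}.$$
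Choose a minimizer $\xi_s$ of $\ell(y,\cdot)$. It also has $h(\xi_s)=O(T)$.

Let $\mathcal V_s$ be the set of all everywhere regular $g$ with skeleton $s$ that are trivial at $v_0$ and at all $v$ with $q_v>e^{CT}$. This is a product set. Put $\pi(s)=\prod_{v\in s}q_v^{-1}$.

We need two estimates. Mertens' theorem gives, for each fixed $A$,
$$\sum_sA^{|s|}\pi(s)\le\prod_{q_v\le e^{CT}}(1+O_A(1/q_v))=T^{O_A(1)}.\tag{4.3}$$
If $\xi\notin\Sigma$ and $h(\xi)=O(T)$, then (4.2) gives $\sum_{v\in R(\xi)}\log q_v=O(T)$. Hence
$$|R(\xi)|=O(T/\log T).\tag{4.4}$$

For $g\in\mathcal V$ we have
$$\ell(g,\xi)^{-1}=e^{-2h(\xi)}\prod_vP_v(g_v,\xi),\qquad P_v(g_v,\xi)=q^{\,2b_\xi(g_v)-d(g_v)}.$$
The Poisson kernel $P_v$ is multiplied by $q$ along the edge towards $\xi$, and by $q^{-1}$ along each of the other $q$ edges. It is therefore harmonic, and its mean over a sphere is its value at the centre.

We now treat three kinds of witnesses.

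**Step 1: witnesses in $\Sigma$.** Let $x\in\Sigma\cap\mathbb P^1(F)$. Then $\Lambda_x$ is defined over $F$. For $g\in\mathcal B$, the definition of types gives
$$\log\ell(zg,x)=\Lambda_x(\mathbf h(g))+O(\delta T+1)=T\Lambda_x(u)+O(\delta T+1).$$
By Lemma 2.1, $\Lambda_x(u)>0$. So for small $\delta$ and large $T$, the point $x$ is not a witness.

**Step 2: witnesses outside $\Sigma\cup\{\xi_s\}$.** By (∗), (3.1) and harmonicity,
$$\sum_{g_v\in M_{i,v}}\mu_v(g_v)P_v(g_v,\xi)\le\frac2q\,P_v(z_{i,v},\xi).$$
If $b_i\le1$, the right side is $O(1/q)$ for $v\notin R(\xi)$, and it is always $O(1)$. Multiply over $v$ and use (4.3) and (4.4). For $\xi\notin\Sigma$ with $h(\xi)=O(T)$, we get
$$\sum_{g\in\mathcal V_s}\mu(g)\,\ell(zg,\xi)^{-1}\le e^{o(T)}\,2^{|s|}\pi(s)\,\ell(y,\xi)^{-1}.$$

These $\xi$ satisfy $\ell(y,\xi)\le e^{O(T)}$. By Lemma 4.1 and dyadic summation, the sum of $\ell(y,\xi)^{-1}$ over those with $\xi\ne\xi_s$ is $O(T)$. Sum over $s$ and apply Markov's inequality. The elements of $\mathcal B$ with such a witness have mass at most $e^{-\eta T+o(T)}$.

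**Step 3: the witness $\xi=\xi_s\notin\Sigma$.** Call a component $g_v\in M_{i,v}$ *typical* if
$$\frac{P_v(g_v,\xi)}{P_v(y_v,\xi)}=\begin{cases}q^{-a_i}&\text{if }b_i\ge2,\\ q^{-d_i}&\text{if }b_i\le1.\end{cases}$$
This can fail in only two ways. The path from $z_{i,v}$ to $g_v$ may start towards $\xi$; this happens on a set of mass at most $q^{-2}$. Or we may have $b_i=1$ and $v\in R(\xi)$; this happens on a set of mass $O(1/q)$.

Multiplying over $v$ as before gives, for a fixed $A$,
$$\sum_{g\in\mathcal V_s}\mu(g)\prod_{g_v\text{ atypical}}q_v\le e^{o(T)}A^{|s|}\pi(s).$$
So, outside a set of total mass $e^{-\delta T+o(T)}$, we have $\sum_{g_v\text{ atypical}}\log q_v\le\delta T$. For the remaining $g\in\mathcal B$,
$$\log\ell(zg,\xi)=\log\ell(y,\xi)+T\Big(\sum_{b_\alpha\le1}d_\alpha u_\alpha+\sum_{b_\alpha\ge2}a_\alpha u_\alpha\Big)+O(\delta T).$$
Moreover,
$$\log\ell(y,\xi)=2h(\xi)-\sum_{v\in s}(2k_v-b_{i_v})\log q_v+O(\delta T).$$
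Apply (4.1) with $\varepsilon=\delta$. This gives
$$\log\ell(zg,\xi)\ge T\,\Theta(u)-O(\delta T)-O_\delta(1).$$
The right side is positive for small $\delta$ and large $T$. So $\xi_s$ is not a witness for these $g$.

The three steps give $\mu(\mathcal B)\to0$. ∎

## 5. Equidistribution

We return to general $Q$. If $Q$ is a division algebra, then $G(\mathbb A)/G(F)$ is compact. In that case put $\operatorname{ht}=1$ and call every $u\in\operatorname{int}\mathcal C$ good. Proposition 4.3 then holds trivially.

Fix $a\ge1$. For $v\notin S$, let $\mathsf T_v$ be the Hecke operator that averages over spheres of radius $a$ in $\mathcal T_v$.

**Lemma 5.1.** Let $\Phi$ be smooth and compactly supported on $K^S\backslash G(\mathbb A)/G(F)$. Let $\Phi_0$ be $\Phi$ minus its projection onto the finitely many functions $\chi\circ\mathrm{Nrd}$ of Lemma 3.2. There is $A>0$ such that
$$|\mathsf T_v\Phi_0(g)|\ll_{\Phi,a}q_v^{-1/4}\operatorname{ht}(g)^A .$$

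*Proof.* On the orthogonal complement of these characters, $\mathsf T_v$ has $L^2$ operator norm $O_a(q_v^{-1/4})$. This is the Gelbart–Jacquet bound [GJ], together with the Jacquet–Langlands correspondence and the temperedness of the continuous spectrum; compare [COU].

The operator $\mathsf T_v$ commutes with archimedean derivatives and preserves the level of $\Phi_0$. Apply the Sobolev inequality on $Ug$, where $U$ is a fixed compact neighbourhood of $1$ in $G(\mathbb A)$. By reduction theory, the map $Ug\to G(\mathbb A)/G(F)$ has fibres of size $\ll\operatorname{ht}(g)^{O(1)}$. The bound follows. ∎

For $W\in C_c(G(F_S)\times\mathbb R^{\mathcal A})$ put
$$\mathcal I_W(t)=\sum_{\gamma\in G(F)}H(\gamma)^{-1}\,W(\gamma,\mathbf h(\gamma)-t).$$

**Proposition 5.2.** The function $\mathcal I_W$ is bounded. If $u\notin\mathcal C$, then $\mathcal I_W(Tu)=0$ for large $T$. If $u$ is good and some $a_i\ge1$, then
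$$\lim_{T\to\infty}\mathcal I_W(Tu)=\frac12\int_{X(\mathbb A)}\int_{\mathbb R^{\mathcal A}}W(x_S,h)\,dh\,d\tau(x).$$

*Proof.* Suppose $u\notin\mathcal C$. Choose $L=\sum l_\alpha D_\alpha$ with $H^0(X,L)\ne0$ and $L(u)<0$. This space of functions is $G$-stable, so it has no common zero on $G$. Given $\gamma$, some member $\phi$ of a fixed basis therefore has $\phi(\gamma)\ne0$. If $\gamma$ lies in a fixed compact subset of $G(F_S)$, the product formula gives
$$0=\sum_v\log|\phi(\gamma)|_v\le L(\mathbf h(\gamma))+O(1).$$
This proves the vanishing.

**Unfolding.** For the other two assertions, positivity and approximation reduce us to
$$W(x,h)=f(x)H_S(x)w(h),$$
where $f\in C_c^\infty(G(F_S))$, $w\ge0$, and $H_S=\prod_{v\in S}H_v$. Put
$$\Phi(g)=\sum_{\gamma\in G(F)}f(\gamma g_S^{-1})\,1_{K^S}(g^S\gamma^{-1}).$$
Then $\mathcal I_W(t)=\int\Phi\,d\mu_t$, which is bounded by Lemma 3.2.

The Tamagawa number of $G$ is $2$ [We]. So the mean of $\Phi$ over $G(\mathbb A)/G(F)$ is
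$$\tfrac12\,|\operatorname{disc}F|^{-3/2}\prod_{v\notin S}(1-q_v^{-2})\int fH_S\,d\tau_S .$$
By Lemma 3.2 and (3.2), the characters contribute exactly the claimed limit. It remains to show that $\int\Phi_0\,d\mu_{Tu}\to0$.

**Isolating one prime.** We use the Turán–Kubilius device, as in [Ka]. Fix $i\in\alpha$ with $a=a_i\ge1$. Let $\delta$ be as in Proposition 4.3. Fix $\delta_2>0$ with $d_i\delta_2\le\delta$ and $2\delta_2<u_\alpha$, and let $0<\delta_1<\delta_2$.

Let $\mathcal P$ be the set of places that split completely in $E$ and satisfy $\delta_1T\le\log q_v\le\delta_2T$. Put
$$p_v=\mu_v(M_{i,v}),\qquad\bar r=\sum_{v\in\mathcal P}p_v,\qquad r(g)=\#\{v\in\mathcal P:g_v\in M_{i,v}\}.$$
By Lemma 3.1 and Chebotarev's theorem, $\bar r\to[E:F]^{-1}\log(\delta_2/\delta_1)$.

Write $t_v=Tu-e_\alpha\log q_v$ and $c=c_S\int w$. By Lemma 3.2 and (3.3), uniformly for $v\in\mathcal P$,
$$\mu_{Tu}\{g_v\in M_{i,v}\}=p_v\,\mu_{t_v}\{g_v=o\}=p_v(c+o(1)).$$
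Likewise, imposing this condition at two distinct places $v,v'$ gives mass $p_vp_{v'}(c+o(1))$. Hence $\int(r-\bar r)^2\,d\mu_{Tu}=c\bar r+o(1)$. Since $\Phi_0$ is bounded, Cauchy–Schwarz gives
$$\int\Phi_0\,d\mu_{Tu}=\frac1{\bar r}\sum_{v\in\mathcal P}\int_{g_v\in M_{i,v}}\Phi_0\,d\mu_{Tu}+O(\bar r^{-1/2}).\tag{5.1}$$

**Averaging at that prime.** Both $\mu_v$ and $\mathbf h_v$ are constant on $M_{i,v}$. By (∗), the summand for $v$ in (5.1) therefore equals
$$p_v\int_{g_v=o}\Big(\mathsf T_v\Phi_0(z_{i,v}g)+O(1/q_v)\Big)\,d\mu_{t_v}(g).$$
Apply Proposition 4.3 with $\eta=\delta_1/(8A)$. Outside a set of mass $o(1)$, we have $\operatorname{ht}(z_{i,v}g)\le e^{\eta T}$. There Lemma 5.1 bounds the integrand by $O(e^{-\delta_1T/8})$. On the exceptional set the integrand is bounded.

Thus each summand is $o(p_v)$, uniformly in $v$. By (5.1),
$$\limsup_{T\to\infty}\Big|\int\Phi_0\,d\mu_{Tu}\Big|\ll\big(\log(\delta_2/\delta_1)\big)^{-1/2},$$
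with a constant independent of $\delta_1$. Let $\delta_1\to0$. ∎

## 6. Proof of Theorem 1

Suppose first that all $a_i=0$. By Lemma 2.2(d), $X$ is a form of $(\mathbb P^1)^3$ with a rational point. It is then a generalized flag variety of a quasi-split group, and the theorem is known by [FMT] and [P1, §§5–6]. From now on assume that some $a_i\ge1$.

**The upper bound.** Since $G(F)$ is discrete in $G(\mathbb A)$, there is a compact neighbourhood $U$ of $1$ in $G(F_S)$ such that the sets $UK^S\gamma$, $\gamma\in G(F)$, are disjoint.

The ratio $H_S(g'g)/H_S(g)$ extends to a positive continuous function on $U\times X(F_S)$. Hence $H\asymp H(\gamma)$ on $UK^S\gamma$. Also $H_S\gg1$, because all $\kappa_i$ are positive. Summing the bound of Lemma 3.2 over unit cubes gives
$$\#\{g\in\mathcal V:e^{\kappa\cdot\mathbf h(g)}\le Y\}\ll Y(\log(2+Y))^{\rho-1}.$$
Comparing volumes, we obtain, for open $Z\subset G(F_S)$ and $B\ge2$,
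$$\#\{\gamma\in G(F)\cap Z:H(\gamma)\le B\}\ll\tau_S(UZ)\,B(\log B)^{\rho-1}.\tag{6.1}$$
Taking $Z=G(F_S)$ proves the upper bound in (a).

**Integration over the cone.** Let $T=\log B$. For nonnegative $\varphi\in C_c(G(F_S))$ and $\theta\in C_c(\mathbb R)$, put
$$N_{\varphi,\theta}(T)=\sum_{\gamma\in G(F)}\varphi(\gamma)\,H(\gamma)^{-1}\,\theta(\log H(\gamma)-T).$$
Give each hyperplane $\Pi_T=\{t:\kappa\cdot t=T\}$ the quotient measure $dt/d(\kappa\cdot t)$. Choose a linear projection $p:\mathbb R^{\mathcal A}\to\Pi_0$ and a nonnegative $\beta\in C_c(\Pi_0)$ of integral $1$. Set
$$W(x,h)=\varphi(x)\,\theta(\log H_S(x)+\kappa\cdot h)\,\beta(p(h)).$$
Then
$$N_{\varphi,\theta}(T)=\int_{\Pi_T}\mathcal I_W(t)\,dt=T^{\rho-1}\int_{\Pi_1}\mathcal I_W(Tu)\,du.\tag{6.2}$$
The last integrand is bounded. For $T\ge1$ it is supported in a fixed bounded set, because $\mathbf h\ge0$ and $\kappa>0$.

By Lemma 4.2, the good vectors meet $\Pi_1$ in a nonempty open set. Proposition 5.2 and Fatou's lemma give $N_{\varphi,\theta}(T)\gg T^{\rho-1}$ for nonzero $\varphi$ and $\theta$. Taking $\theta$ supported in $[-1,0]$ proves the lower bound in (a).

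In the cases listed in (b), all of $\operatorname{int}\mathcal C$ is good, by Lemmas 2.3 and 4.2. By (2.1), $\frac12\operatorname{vol}(\mathcal C\cap\Pi_1)=\alpha(X)$. Dominated convergence in (6.2) gives
$$T^{1-\rho}N_{\varphi,\theta}(T)\longrightarrow\alpha(X)\int\varphi\,d\tau\int\theta .$$

Approximate $s\mapsto e^s1_{[\log\varepsilon,0]}(s)$ from above and below by functions $\theta$. Use (6.1) to discard the points with $H\le\varepsilon B$, and let $\varepsilon\to0$. We obtain
$$\frac1{B(\log B)^{\rho-1}}\sum_{H(\gamma)\le B}\varphi(\gamma)\longrightarrow\alpha(X)\int\varphi\,d\tau.\tag{6.3}$$

As $Z$ runs through the complements of an exhaustion of $G(F_S)$ by compact sets, $\tau_S(UZ)\to0$. So (6.1) extends (6.3) to every continuous $\varphi$ on $X(F_S)$. The case $\varphi=1$ is (1.1). Since $S$ may be arbitrarily large, equidistribution follows. ∎

## 7. Proof of Corollary 2

The case $n=0$ is $\mathbb P^3$, where the result is classical. For $n\ge1$ the quadric contains an $F$-line, so we may identify it with $\{\det=0\}\subset\mathbb P(M_2)$. We may take the lines to be $\{g:gx_j=0\}$, for distinct $x_1,\dots,x_n\in\mathbb P^1(F)$. They are stable under left multiplication.

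The strict transform $D_0$ of the quadric has $(a,b)=(1,0)$. The exceptional divisors $D_j$ have types $(x_j,0,1)$. Thus $\sigma(Y_n)=0$, and Theorem 1(b) applies.

By (3.1), $-K=2D_0+\sum_{j\ge1}D_j$. By Lemma 2.1, $\mathcal C$ is the positive orthant with the $n$ disjoint regions
$$u_j>u_0+\sum_{k\ge1,\ k\ne j}u_k\qquad(1\le j\le n)$$
removed. The integral of $e^{-2u_0-u_1-\dots-u_n}$ over the orthant is $\frac12$. Over each removed region it is $\frac13\cdot2^{1-n}$. Formula (2.1) now gives the stated value of $\alpha(Y_n)$.

For $n=4$, the class $-K$ is the pullback of $\mathcal O(1,1,1,1)$ under $g\mapsto(gx_1,\dots,gx_4)$. This map identifies $G(F)$ with the quadruples of distinct points having the cross-ratio of $(x_1,\dots,x_4)$. ∎
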